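\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{ThB}{Baernstein's Theorem}
\newtheorem*{ThH}{H\"ormander--Bombieri Theorem}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Lp}{\mathcal L}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[Uniqueness sets on rays]{Uniqueness sets on rays for Fock-type spaces and Zalik's problem on translates of the Gaussian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all positive sequences that are uniqueness sets for the Fock-type space of order $\rho\ge1$. No density or separation is assumed. The criterion is a nonlinear Hilbert inequality for the counting function. It gives the critical uniqueness type of an arbitrary sequence on a ray, and hence the radius of completeness of an arbitrary system of exponentials with positive exponents. We also prove that moving the points of a planar uniqueness set along circles to a ray preserves uniqueness. At the critical density, uniqueness is governed by the oscillation of a Sturm--Liouville equation.

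As an application, we describe all discrete sets of translates of the Gaussian that span $L^p(\R)$, $1\le p<\infty$.
\end{abstract}

\subjclass[2020]{Primary 30D15; Secondary 30H20, 42A65.}
\keywords{entire functions, uniqueness set, Fock space, completeness of translates}

\maketitle

\section{Introduction and main results}

Denote by $\mathcal E_{\rho,\sigma}$ the class of entire functions whose type with respect to the order $\rho$ is at most $\sigma$. The {\bf Fock-type space} $\F_\rho$ consists of the entire functions with
$$\int_\C|F(z)|^2e^{-2|z|^\rho}\dd A(z)<\infty,$$
where $A$ is the area measure. We have
\begin{equation}\label{incl}
\bigcup_{\sigma<1}\mathcal E_{\rho,\sigma}\subset\F_\rho\subset\mathcal E_{\rho,1}.
\end{equation}
Discrete sets are always taken with multiplicities. Such a set $Z$ is a {\bf uniqueness set} for a class of entire functions if no non-zero function of the class vanishes on $Z$. As in \cite{K1}, the {\bf critical uniqueness type} of $Z$ is
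$$\sigma_U(Z)=\inf\{\sigma:\ Z\text{ is not a uniqueness set for }\mathcal E_{\rho,\sigma}\}.$$

Two classical approximation problems lead to uniqueness sets on rays. For $\rho=1$, the number $\sigma_U(\Lambda)$ is the radius of the largest disk in which the exponentials $e^{\lambda z}$, $\lambda\in\Lambda$, are complete \cite[Lecture 3]{LL}; positive $\lambda$ correspond to Dirichlet polynomials. For $\rho=2$, real uniqueness sets for $\F_2$ correspond to systems of translates $e^{-\pi(t-\lambda)^2}$ that are complete in $L^2(\R)$. The problem of describing these systems goes back to Zalik \cite{Za}. He proved completeness when $\sum|\lambda|^{-2-\eps}=\infty$ for some $\eps>0$, and incompleteness when $\sum|\lambda|^{-2}<\infty$. Ascensi \cite{As} treated sequences which have a non-critical density.

Kononova \cite{K1,K2,K3} computes $\sigma_U$ for sets with angular density, and points out in \cite{K1} how few explicit expressions for this quantity are available. Without a density, one has the limit set approach of Azarin and Giner \cite{AG}, and Khabibullin's sharp upper bound in terms of the upper density \cite{Kh1,Kh2}. Extremal problems for functions with only positive zeros are studied in \cite{BS,Po}. There are also general duality theorems, in which $Z$ is tested against all Jensen measures in the plane. They are due to Khabibullin (see \cite{Kh2,KTK}), and an exact version for $\F_2$ was recently obtained by Hou and Yang \cite{HY}.

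Here we solve the uniqueness problem for all sequences on a ray, for every $\rho\ge1$, by an inequality in one real variable. For general planar sets we obtain the best possible non-uniqueness condition in terms of the moduli. Orders $\rho<1$ are not treated.

From now on $\rho\ge1$. A {\bf positive sequence} is a sequence $\Lambda=(\lambda_j)_{j\ge1}$ with $0<\lambda_1\le\lambda_2\le\dots\to\infty$. We put
$$n_\Lambda(r)=\#\{j:\lambda_j\le r\},\qquad \Lambda_m=(\lambda_j)_{j>m}.$$
Let $\Lp g(x)=\int_0^\infty e^{-xt}g(t)\dd t$, and let $\|g\|$ be the norm in $L^2(0,\infty)$.

{\it The {\bf Hilbert constant} $H_\rho(\Lambda)$ is the least $H\in[0,\infty]$ such that
\begin{equation}\label{H}
\int_0^\infty n_\Lambda\bigl((\Lp g(x))^{2/\rho}\bigr)\dd x\le H\|g\|^2
\end{equation}
for all non-negative $g\in L^2(0,\infty)$.}

The same definition applies to finite sequences. With $r^\rho$ in place of $n_\Lambda(r)$, inequality \eqref{H} becomes Hilbert's inequality $\|\Lp g\|^2\le\pi\|g\|^2$, in which the constant $\pi$ is sharp.

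\begin{theorem}\label{T1}
For a positive sequence $\Lambda$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Lambda$ is not a uniqueness set for $\F_\rho$;
\item[(ii)] $H_\rho(\Lambda_m)\le1$ for some $m$;
\item[(iii)] no sequence $(z_j)\subset\C$ with $|z_j|=\lambda_j$ is a uniqueness set for $\F_\rho$.
\end{enumerate}
\end{theorem}

In particular, the moduli of any uniqueness set in $\C\setminus\{0\}$ again form a uniqueness set.

\begin{corollary}\label{C1}
For every positive sequence $\Lambda$,
$$\sigma_U(\Lambda)=\lim_{m\to\infty}H_\rho(\Lambda_m).$$
If $Z=(z_j)$ and $|z_j|=\lambda_j$, then $\sigma_U(Z)\le\sigma_U(\Lambda)$.
\end{corollary}

Together with Hilbert's inequality, this gives Khabibullin's bound $\sigma_U(Z)\le\pi\limsup n_\Lambda(r)/r^\rho$.

Every test function $g$ bounds $H_\rho$ from below. The next theorem gives matching bounds from above. It is enough to state it for finite sequences, since $H_\rho(\Lambda)$ is the supremum of the Hilbert constants of the initial segments of $\Lambda$.

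\begin{theorem}\label{T2}
The constant $H_\rho(\lambda_1,\dots,\lambda_N)$ is the infimum of those $\sigma>0$ for which there exist $x_j,c_j>0$ with
\begin{equation}\label{test}
\sum_{k=1}^N\frac{c_k}{x_j+x_k}\le\lambda_j^{\rho/2},\qquad
\sum_{k=1}^N\frac{2c_jc_k}{(x_j+x_k)^2}\ge\frac1\sigma,\qquad 1\le j\le N.
\end{equation}
\end{theorem}

In Example 1 we use the two bounds to find $\sigma_U$ in closed form for a family of sets without density.

Rays that are far enough apart do not interact.

\begin{theorem}\label{T3}
Suppose that a discrete set $Z$ lies on finitely many rays issuing from the origin, any two of which make an angle at least $2\pi/\rho$. Then $Z$ is a uniqueness set for $\F_\rho$ if and only if its part on one of the open rays is such a set. This property is not affected by adding or removing finitely many points.
\end{theorem}

If $n_\Lambda(r)\sim Dr^\rho$, then $\sigma_U(\Lambda)=\pi D$. For $D=1/\pi$, the inclusions \eqref{incl} do not decide whether $\Lambda$ is a uniqueness set for $\F_\rho$. To treat this case, define $q$ by
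$$n_\Lambda(r)=\frac{r^\rho}{\pi}\bigl(1+q(\rho\log r)\bigr).$$
A second order linear equation is called {\bf oscillatory} if its non-zero solutions have arbitrarily large zeros.

\begin{theorem}\label{T4}
Suppose that $q(t)=O(t^{-2})$ as $t\to+\infty$, and put $q_\pm(t)=q(t)\pm t^{-5/2}$.
\begin{enumerate}
\item[A.] If the equation $\frac{\pi^2}{2}Y''+q_+Y=0$ is not oscillatory, then $\Lambda$ is not a uniqueness set for $\F_\rho$.
\item[B.] If the equation $\frac{\pi^2}{2}Y''+q_-Y=0$ is oscillatory, then $\Lambda$ is a uniqueness set for $\F_\rho$.
\end{enumerate}
\end{theorem}

Our last theorem solves Zalik's problem.

\begin{theorem}\label{T5}
Let $1\le p<\infty$, let $Z\subset\R$ be a discrete set of distinct points, and put $n_\pm(r)=\#\{\lambda\in Z:0<\pm\lambda\le r\}$. The system $\{e^{-\pi(t-\lambda)^2}\}_{\lambda\in Z}$ is incomplete in $L^p(\R)$ if and only if there is $m$ such that
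$$\int_0^\infty\bigl(n_\pm(\Lp g(x))-m\bigr)_+\dd x\le\frac\pi2\|g\|^2$$
for both signs and all non-negative $g\in L^2(0,\infty)$.

In particular, if $Z=(\lambda_j)$, where $\lambda_j=\sqrt{2j(1-c/\log^2j)}$ for large $j$, then the system is complete if and only if $c>\pi^2/8$.
\end{theorem}

Several of our tools have earlier sources. The passage from Green functions to subharmonic minorants, and from these to entire functions, follows Khabibullin's scheme. He also found the connection with Paley's problem \cite{Kh1}, in which Baernstein's star function is a standard tool (see, e.g., \cite{RW}). The main new step is Lemma \ref{green}, where the star function is transplanted by a rational function fitted to the given Green function. Such rational functions are familiar as conformal maps onto quadrature domains \cite{AS}. Theorem \ref{T4} has a linear relative in Yafaev's study \cite{Ya} of the eigenvalues of perturbed Carleman operators.

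\section{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}

Put $a_j=\lambda_j^{\rho/2}$. For $g\ge0$, $g\ne0$, the function $\Lp g$ is strictly decreasing on $(0,\infty)$, and $\Lp g(x)\le\|g\|/\sqrt{2x}$. Let $X_j(g)$ be the length of the interval $\{x>0:\Lp g(x)\ge a_j\}$. Then \eqref{H} reads
$$\sum_jX_j(g)\le H\|g\|^2.$$
We note that
\begin{equation}\label{triv}
H_\rho(\Lambda)\le\frac12\sum_ja_j^{-2},\qquad H_\rho(t\Lambda)=t^{-\rho}H_\rho(\Lambda),
\end{equation}
and that $H_\rho$ does not increase when points are moved to the right.

\begin{lemma}\label{interp}
Given finitely many pairs $x_j,a_j>0$, there exist $c_j\ge0$ such that the functions
\begin{equation}\label{rat}
g_0(t)=\sum_kc_ke^{-x_kt},\qquad f(z)=\Lp g_0(z)=\sum_k\frac{c_k}{z+x_k}
\end{equation}
satisfy $f(x_j)\ge a_j$ for all $j$, with equality when $c_j>0$. Moreover, $\|g_0\|\le\|g\|$ whenever $\Lp g(x_j)\ge a_j$ for all $j$.
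\end{lemma}

\begin{proof}
The function $2\sum c_ja_j-\sum c_jc_k/(x_j+x_k)$ attains its maximum on the set $\{c_j\ge0\}$. The first order conditions at a maximum point give the first assertion. Next, $\|g_0\|^2=\sum c_ja_j\le\sum c_j\Lp g(x_j)=\langle g,g_0\rangle$.
\end{proof}

The implication {\it (iii)$\Rightarrow$(i)} is trivial.

\medskip
{\it (i)$\Rightarrow$(ii)}

If $\sum1/a_j<\infty$, then (ii) follows from \eqref{triv}. So we assume that $\sum1/a_j=\infty$.

Let $F\in\F_\rho\setminus\{0\}$ vanish on $\Lambda$. The mean value inequality on disks of radius $(1+|z|)^{1-\rho}$ gives $|F(z)|\le C(1+|z|)^{\rho-1}e^{|z|^\rho}$. After dividing $F$ by a polynomial and replacing $\Lambda$ by a tail, we may assume that $|F(z)|\le e^{|z|^\rho}$. Fix $\lambda_0\in(0,\lambda_1)$ with $F(\lambda_0)\ne0$, and put $a_0=\lambda_0^{\rho/2}$.

Suppose that $H_\rho(\Lambda_m)>1$. By Lemma \ref{interp}, there are a finite set $J\subset\{j>m\}$, numbers $x_j>0$, $j\in J$, and functions \eqref{rat} such that
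$$f(x_j)\ge a_j\quad(j\in J),\qquad \sum_{j\in J}x_j>\|g_0\|^2 .$$
Put $S=\sum c_k$ and $x^*=\max x_j$, so that $S/(x+x^*)\le f(x)\le S/x$. Since $f(x^*)\ge a_{m+1}$, we have $x^*\le S/a_{m+1}$. For $j\in J\cup\{0,\dots,m\}$ the equation $f(X_j)=a_j$ has a positive solution, and
$$X_0\le\frac S{a_0},\qquad X_j\ge S\Bigl(\frac1{a_j}-\frac1{a_{m+1}}\Bigr)\quad(1\le j\le m),\qquad X_j\ge x_j\quad(j\in J).$$

Since ${\rm Re}\,f>0$ in the closed right half-plane, $F(f^{2/\rho})$ is bounded and holomorphic there. It vanishes, with the required multiplicities, at the points $X_j<X_0$, $j\ge1$. By the Poisson--Jensen inequality and Plancherel's theorem,
$$\log|F(\lambda_0)|+\sum_{j\in J\cup\{1,\dots,m\}}\log\frac{X_0+X_j}{X_0-X_j}\le\frac1\pi\int_\R\frac{X_0|f(i\eta)|^2}{X_0^2+\eta^2}\dd\eta\le\frac{2\|g_0\|^2}{X_0}.$$
Each term of the sum is at least $2X_j/X_0$. Thus the terms with $j\in J$ already add up to more than the right-hand side, and
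$$2a_0\sum_{j=1}^m\Bigl(\frac1{a_j}-\frac1{a_{m+1}}\Bigr)\le-\log|F(\lambda_0)|.$$
By monotone convergence, the left-hand side tends to infinity with $m$. Hence $H_\rho(\Lambda_m)\le1$ for large $m$.

\medskip
{\it (ii)$\Rightarrow$(iii)}

Call a domain $D$ {\bf admissible} if it is bounded, has smooth boundary, and contains the origin. It may be multiply connected. Let $\omega$ be its harmonic measure at the origin, and let
$$V(z)=\int\log|1-\zeta/z|\dd\omega(\zeta)$$
be its Green function with pole at the origin, extended by zero. This function is non-negative, continuous and subharmonic in $\C\setminus\{0\}$. Put
$$B(r)=\max_{|z|=r}V(z),\quad I(r)=\frac1{2\pi}\int_0^{2\pi}V(re^{i\theta})\dd\theta,\quad E=\int|\zeta|^\rho\dd\omega(\zeta).$$
Since $V+\log|z|$ is subharmonic in $\C$, the function $B(r)+\log r$ is non-decreasing. Since $I(r)=\int\log^+(|\zeta|/r)\dd\omega(\zeta)$, we have
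\begin{equation}\label{IE}
\int_0^\infty I(r)\dd(r^\rho)=\frac E\rho .
\end{equation}

\begin{ThB}[{\cite[Theorem A]{Ba}}]
Let $V$ be subharmonic in $\C\setminus\{0\}$. Then
$$V^*(re^{i\theta})=\sup_{|T|=2\theta}\int_TV(re^{i\varphi})\dd\varphi,\qquad r>0,\quad0\le\theta\le\pi,$$
where $T$ runs over measurable subsets of $[-\pi,\pi]$, is continuous. It is subharmonic in the open upper half-plane.
\end{ThB}

\begin{lemma}\label{green}
Let $D$ be admissible, and let $r_j$ be finitely many radii with $B(r_j)>0$. Then there are functions of the form \eqref{rat}, with $c_k\ge0$, such that
$$f\bigl(B(r_j)/2\bigr)\ge r_j^{\rho/2}\quad\text{for all }j,\qquad 2\|g_0\|^2\le E.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{interp} to the pairs $x_j=B(r_j)/2$, $r_j^{\rho/2}$, and put $\Phi=f^{2/\rho}$. The function $f$ maps the quadrant $\{x-iy:x,y>0\}$ into the first quadrant. Since $\rho\ge1$, the function $\Phi$ maps it into the upper half-plane.

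Hence $s=V^*\circ\Phi$ is subharmonic in this quadrant and continuous in its closure. It vanishes on the positive axis, and $0\le s(-i\eta)\le2\pi I(|\Phi(i\eta)|)$. It is $O(\log|z|)$ at infinity, because $zf(z)$ has a non-zero limit. Therefore $s$ is majorized by its Poisson integral:
$$s(x-iy)\le\int_0^\infty\frac{8xy\eta\,I(|\Phi(i\eta)|)}{|(x-iy)^2+\eta^2|^2}\dd\eta .$$
We divide by $2y$ and let $y\to0$. We have $\arg\Phi(x-iy)\sim\frac2\rho\,y|f'(x)|/f(x)$. By continuity of $V$, we also have $V^*(r'e^{i\theta})/(2\theta)\to B(r)$ as $r'\to r$, $\theta\to0$. Thus
\begin{equation}\label{normal}
\frac2\rho\,\frac{|f'(x)|}{f(x)}\,B(\Phi(x))\le\int_0^\infty\frac{4x\eta}{(x^2+\eta^2)^2}\,I(|\Phi(i\eta)|)\dd\eta .
\end{equation}

Expansion in partial fractions gives
$$|\Phi(i\eta)|^\rho=f(i\eta)f(-i\eta)=\sum_jc_jf(x_j)\frac{2x_j}{x_j^2+\eta^2},$$
so that
$$-\frac{\rm d}{{\rm d}\eta}|\Phi(i\eta)|^\rho=\sum_jc_jf(x_j)\frac{4x_j\eta}{(x_j^2+\eta^2)^2}.$$
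Take $x=x_j$ in \eqref{normal}, multiply by $c_jf(x_j)$, and sum over $j$. Substituting $r=|\Phi(i\eta)|$ and using \eqref{IE}, we get
$$2\sum_jc_j|f'(x_j)|\,B(\Phi(x_j))\le E.$$
If $c_j>0$, then $\Phi(x_j)=r_j$ and $B(\Phi(x_j))=2x_j$. So the left-hand side equals
$$4\sum_{j,k}\frac{c_jc_kx_j}{(x_j+x_k)^2}=2\sum_{j,k}\frac{c_jc_k}{x_j+x_k}=2\|g_0\|^2 .$$
\end{proof}

For a finite set $Z$, let $u_Z$ be the largest subharmonic function in $\C$ that does not exceed $|z|^\rho$ and whose Riesz measure dominates the counting measure of $Z$. Its existence is part of the next proof.

\begin{lemma}\label{envelope}
Let $Z=(z_j)\subset\C\setminus\{0\}$ be finite, and let $C\ge0$. If $\sum_jV(z_j)\le E+C$ for all admissible domains, then $u_Z(0)\ge-C$.
\end{lemma}

\begin{proof}
Put $P(z)=\sum\log|1-z/z_j|$ and $Q=|z|^\rho-P$. The function $Q:\C\to(-\infty,\infty]$ is continuous and bounded below. By the maximum principle, its subharmonic minorants are locally uniformly bounded above. Their regularized supremum $v$ is again a minorant, and $u_Z=P+v$.

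Poisson modification in small disks shows that $v$ is harmonic in the open set $\Omega=\{v<Q\}$. On $\C\setminus\Omega$ it coincides with $Q$. By the continuity principle \cite[Theorem 3.1.3]{Ra}, $v$ is continuous in $\C$.

The set $\Omega$ is bounded. Indeed, let $P_R(z)$ be the average of $P$ over the annulus $R<|\zeta-z|<2R$. Then $P_R\ge P$, with equality for large $|z|$. For large $R$, the Laplacian of $P_R$ is $O(R^{-2})$ and is supported in $\{R/2\le|z|\le3R\}$. Hence $|z|^\rho-P_R$ is a subharmonic minorant of $Q$ that equals $Q$ near infinity.

If $0\notin\Omega$, then $v(0)=0$. Otherwise, fix $\eps>0$. Choose an open set with smooth boundary that is relatively compact in $\Omega$ and contains the compact set $\{Q-v\ge\eps\}\cup\{0\}$. Its component $D$ containing the origin is admissible, and
$$u_Z(0)=v(0)=\int v\dd\omega\ge\int Q\dd\omega-\eps=E-\sum_jV(z_j)-\eps\ge-C-\eps .$$
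\end{proof}

\begin{ThH}[{\cite[Theorems 4.4.4, 4.4.5]{Ho}}]
If $v\not\equiv-\infty$ is subharmonic in $\C$, then there is an entire function $G\ne0$ with $\int|G|^2e^{-2v}(1+|z|^2)^{-3}\dd A<\infty$.
\end{ThH}

\begin{lemma}\label{entire}
Let $u\not\equiv-\infty$ be subharmonic in $\C$, with $u\le|z|^\rho$. Suppose that its Riesz measure dominates the counting measure of a discrete set $Z$. Then $Z$, with any three of its points removed, is not a uniqueness set for $\F_\rho$.
\end{lemma}

\begin{proof}
Let $\Pi$ be an entire function with zero set $Z$. Then $u-\log|\Pi|$ extends to a subharmonic function $v$. Take $G$ from the theorem above and divide $G\Pi$ by the three corresponding linear factors.
\end{proof}

Now let $H_\rho(\Lambda_m)\le1$ and $|z_j|=\lambda_j$. Let $Z$ consist of the points $z_j$ and three more points of modulus $\lambda_1$. We claim that
\begin{equation}\label{defect}
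\sum_{z\in Z}V(z)\le E+C
\end{equation}
with $C$ independent of the admissible domain.

Put $b=B(\lambda_{m+1})$. Apply Lemma \ref{green} to those $\lambda_j$, $j>m$, for which $B(\lambda_j)>0$. If $b>1$, include also the radius $r_*=\lambda_{m+1}e^{b-1}$, for which $B(r_*)\ge1$. (If there are no radii, take $g_0=0$.) The numbers $X_j=X_j(g_0)$, $j>m$, satisfy
$$2X_j\ge B(\lambda_j),\qquad 2\sum_{j>m}X_j\le2\|g_0\|^2\le E.$$
If $b>1$, then $f(1/2)\ge a_{m+1}e^{\rho(b-1)/2}$. Since $xf(x)$ increases, this gives $2X_{m+1}\ge e^{\rho(b-1)/2}$. So in all cases
$$\sum_{j>m+1}B(\lambda_j)\le E+1-e^{\rho(b-1)/2}.$$
At each of the remaining $m+4$ points of $Z$ we have $V\le b+\log(\lambda_{m+1}/\lambda_1)$. The function $(m+4)b-e^{\rho(b-1)/2}$ is bounded above, and \eqref{defect} follows.

Let $Z_N$ be the initial segments of $Z$. The functions $u_{Z_N}$ decrease, and $u_{Z_N}(0)\ge-C$ by Lemma \ref{envelope}. They therefore converge, pointwise and in $L^1_{\rm loc}$, to a function $u$ satisfying the assumptions of Lemma \ref{entire}. This gives (iii).

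Theorem \ref{T1} is proved.\hfill$\Box$

\medskip
We turn to Corollary \ref{C1}. Put $H=\lim H_\rho(\Lambda_m)$, and note that $\sigma_U(tZ)=t^{-\rho}\sigma_U(Z)$. If $t^\rho>\sigma_U(\Lambda)$, then by \eqref{incl} the sequence $t\Lambda$ satisfies (i), and so $H\le t^\rho$ by \eqref{triv}. If $t^\rho>H$, then $t\Lambda$ satisfies (ii), and (iii) gives $\sigma_U(Z)\le t^\rho$. Thus $\sigma_U(Z)\le H\le\sigma_U(\Lambda)$, and we may take $Z=\Lambda$.\hfill$\Box$

\medskip
If $n_\Lambda(r)\sim Dr^\rho$, then Hilbert's inequality gives $H\le\pi D$. Replacing $g$ by $tg$, $t\to\infty$, and using Fatou's lemma, we get $H\ge D\|\Lp g\|^2/\|g\|^2$. Hence $\sigma_U(\Lambda)=\pi D$, as stated in the introduction.

\section{Proof of Theorem \ref{T2}}

We prove the upper bound in a form that allows infinitely many points and weights.

\begin{lemma}\label{schur}
Let $a_j,x_j,c_j>0$ and $m_j\ge0$, where $j$ runs over a countable set. Suppose that for every $j$
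$$\sum_k\frac{c_k}{x_j+x_k}\le a_j,\qquad\sum_k\frac{2c_jc_k}{(x_j+x_k)^2}\ge\frac{m_j}\sigma .$$
Then $\sum m_jX_j(g)\le\sigma\|g\|^2$ for every $g\ge0$.
\end{lemma}

\begin{proof}
Put $X_j=X_j(g)$ on an arbitrary finite set of indices and $X_j=0$ elsewhere. Let $t_j=X_j/x_j$ and $g_1(t)=\sum c_jt_je^{-X_jt}$. The number $T=(X_j+X_k)/(x_j+x_k)$ lies between $t_j$ and $t_k$. Hence $t_j+t_k-t_jt_k/T\ge T$, where $0/0=0$. Therefore
\begin{align*}
\|g\|^2&\ge2\langle g,g_1\rangle-\|g_1\|^2\ge\sum_{j,k}c_jc_k\Bigl(\frac{t_j+t_k}{x_j+x_k}-\frac{t_jt_k}{X_j+X_k}\Bigr)\\
&\ge\sum_{j,k}c_jc_k\frac{X_j+X_k}{(x_j+x_k)^2}\ge\frac1\sigma\sum_jm_jX_j .
\end{align*}
\end{proof}

Let $\sigma_0$ be the infimum in Theorem \ref{T2}. The lemma gives $H_\rho\le\sigma_0$.

For the converse, let $x=(x_1,\dots,x_N)$ with $x_j>0$ and $\sum x_j=1$. The function
$$\sum_{j,k}\frac{e^{v_j+v_k}}{(x_j+x_k)^2}-\sum_jv_j,\qquad v\in\R^N,$$
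has positive definite Hessian and tends to infinity with $|v|$. So it has a unique minimum point, which depends continuously on $x$. The numbers $c_j=e^{v_j}$ at this point satisfy
$$\sum_k\frac{2c_jc_k}{(x_j+x_k)^2}=1,\qquad1\le j\le N$$
(this is Sinkhorn's scaling \cite{Si}). In particular, $c_j\le\sqrt2\,x_j$. Define $g_0$ and $f$ by \eqref{rat}. Multiplying the last equations by $x_j$ and summing, we get $\|g_0\|^2=1$.

Fix $0<\eps<N^{-2}$ and put
$$\alpha_j(x)=\frac{f(x_j)^2}{a_j^2}\le L:=\frac{2N^2}{a_1^2},\qquad\theta(x)=\sum_j\bigl(x_j\alpha_j(x)+\eps\bigr).$$
The continuous map $x_j\mapsto(x_j\alpha_j+\eps)/\theta$ takes the simplex $\{\sum x_j=1,\ x_j\ge\eps/(L+N\eps)\}$ into itself. By Brouwer's theorem it has a fixed point, at which $\alpha_j=\theta-\eps/x_j$.

Since $\alpha_j<\theta$, the numbers $x_j$ and $c_j/\sqrt\theta$ satisfy \eqref{test} with $\sigma=\theta$. So $\sigma_0\le\theta$. On the other hand, if $\theta>\sqrt\eps$ and $g=g_0/(\theta-\sqrt\eps)^{1/2}$, then $X_j(g)\ge x_j$ whenever $x_j\ge\sqrt\eps$. Thus in any case
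$$H_\rho\ge(1-N\sqrt\eps)(\theta-\sqrt\eps)\ge(1-N\sqrt\eps)(\sigma_0-\sqrt\eps).$$
It remains to let $\eps\to0$. Theorem \ref{T2} is proved.\hfill$\Box$

\medskip
\paragraph{\bf Example 1.}
Let $b>1$ and $\mu>0$. Let $\Lambda$ consist of the points $b^{k/\rho}$, $k\ge1$, with multiplicities $\lfloor\mu b^k\rfloor$. This set has no density. We show that
$$\sigma_U(\Lambda)=\mu\Theta,\qquad\Theta=\sum_{k\in\mathbb Z}\frac1{b^{k/2}+b^{-k/2}}=\frac12\Bigl(\sum_{k\in\mathbb Z}b^{-k^2/2}\Bigr)^2,$$
where the last equality is Jacobi's identity. For $k\in\mathbb Z$ put $x_k=b^{-k}$ and $c_k=b^{-k/2}/\Theta$. Then
$$\sum_k\frac{c_k}{x_j+x_k}=b^{j/2},\qquad\sum_k\frac{2c_jc_k}{(x_j+x_k)^2}=\frac{b^j}\Theta$$
(in the second sum, pair the indices $k=j\pm l$). Lemma \ref{schur} gives $\sigma_U(\Lambda)\le\mu\Theta$.

Conversely, let $g=(1+\eps)\sum_{k=N+1}^{2N}c_ke^{-x_kt}$. Then $\|g\|^2\le(1+\eps)^2N/\Theta$, and $\Lp g(x_j)\ge b^{j/2}$ for all but $O_\eps(1)$ indices $j\in(N,2N]$. Each of these indices contributes at least $\mu-b^{-j}$ to the left-hand side of \eqref{H}. Letting $N\to\infty$ and then $\eps\to0$, we get $H_\rho(\Lambda_m)\ge\mu\Theta$ for every $m$.

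By Corollary \ref{C1}, \eqref{triv} and monotonicity, the answer is the same for every sequence with $\lambda_j'/\lambda_j\to1$. In particular, the multiple points can be split.

\section{Proof of Theorem \ref{T3}}

Suppose that none of the parts of $Z$ on the open rays is a uniqueness set. We show that $Z$, with any finite set added, is not a uniqueness set. This implies both assertions.

Consider one ray, and let $\lambda_j$ be the moduli of the points on it. Condition (ii) of Theorem \ref{T1} involves only the numbers $a_j=\lambda_j^{\rho/2}$. Hence $(a_j)$ is not a uniqueness set for $\F_2$. The space $\F_2$ is invariant under $F(z)\mapsto F(z+2)e^{-4z}$. Applying Theorem \ref{T1} again, we find $m$ such that $a_j>2$ for $j>m$, and
$$H_2\bigl((a_j-2)_{j>m}\bigr)\le1 .$$
(If the ray contains finitely many points, this tail is empty.)

For the moment we work with the order $2$. Let $S=(a_j)_{m<j\le N}$ and ${\rm Re}\,w\le2$. Since $|a_j-w|\ge a_j-2$, the moduli of the points of $S-w$ have Hilbert constant at most $1$. Lemma \ref{green} then gives $\sum V(a_j-w)\le E$ for every admissible domain, so $u_{S-w}(0)=0$ by Lemma \ref{envelope}. The function $|z+w|^2-|z|^2$ is harmonic in $z$, and therefore
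$$u_S(w)=|w|^2+u_{S-w}(0)=|w|^2.$$
Letting $N\to\infty$, we obtain a subharmonic function $u\le|z|^2$ which equals $|z|^2$ for ${\rm Re}\,z\le2$, and whose Riesz measure dominates $\sum_{j>m}\delta_{a_j}$.

The disks $|z-\zeta_k|<1/\sqrt2$, where $\zeta_k=1+2ik$ and $k\ge1$, are disjoint and lie in the strip $1/4<{\rm Re}\,z<2$. In the $k$-th disk we replace $u$ by
$$|z|^2-|z-\zeta_k|^2+\tfrac12\log\bigl(2e|z-\zeta_k|^2\bigr).$$
This function does not exceed $|z|^2$, and it agrees with $|z|^2$ to first order on the boundary circle. So the modified function $u$ is subharmonic. It has an additional unit mass at each $\zeta_k$, and it equals $|z|^2$ for ${\rm Re}\,z\le1/4$.

Now return to the order $\rho$. If our ray is $\arg z=\vartheta$, put
$$U(z)=u\bigl((e^{-i\vartheta}z)^{\rho/2}\bigr),\qquad|\arg z-\vartheta|<\pi/\rho .$$
Then $U=|z|^\rho$ near each boundary point of this sector. The sectors of different rays are disjoint, and outside them we put $U=|z|^\rho$. We get a subharmonic function $U\le|z|^\rho$.

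By Lemma \ref{entire}, some $F\in\F_\rho\setminus\{0\}$ vanishes at all but finitely many points of $Z$, and also at infinitely many points off the rays. Multiplying $F$ by a rational function bounded at infinity, we can move finitely many of the latter zeros to any prescribed positions. Theorem \ref{T3} is proved.\hfill$\Box$

\section{Proof of Theorem \ref{T4}}

Put $\kappa=\pi^2/2$. For $g\ge0$, $g\ne0$, and $f=\Lp g$, define
$$y(s)=e^{-s/2}f(e^{-s}),\qquad\tau(s)=s+2\log y(s)=2\log f(e^{-s}).$$
Note that $\tau'>0$. The function $y$ is the convolution of $e^{s/2}g(e^s)$ with $e^{-s/2}\exp(-e^{-s})$. The Fourier transform of the latter function is $\Gamma(\frac12+i\xi)$, and $|\Gamma(\frac12+i\xi)|^2=\pi/\cosh\pi\xi$. Hence
$$\pi\|g\|^2=\frac1{2\pi}\int_\R|\widehat y(\xi)|^2\cosh\pi\xi\dd\xi .$$
In particular, $y,y'\in L^2(\R)$ and $y(\pm\infty)=0$.

The tail $\Lambda_m$ corresponds to the function $q_m(t)=\max(q(t)-\pi me^{-t},-1)$. The substitution $x=e^{-s}$ in \eqref{H} shows that $H_\rho(\Lambda_m)\le1$ if and only if, for all $g$,
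\begin{equation}\label{form}
\int_\R q_m(\tau(s))\,y(s)^2\dd s\le\frac1{2\pi}\int_\R(\cosh\pi\xi-1)|\widehat y(\xi)|^2\dd\xi .
\end{equation}

Fix $M$ such that $|q_\pm(t)|\le M/t^2$ for large $t$. If $\kappa Y''+q_\pm Y=0$ and $Y\ne0$ on an interval, then $R=tY'/Y$ satisfies $tR'=R-R^2-t^2q_\pm/\kappa$ there. Choose $K\ge1$ so large that, for large $t$,
\begin{equation}\label{K}
tR'\le-\frac{R^2}2\quad\text{when }|R|\ge K,\qquad\text{and}\qquad\frac{\kappa K^2+M}{2K-1}\le\kappa K-1 .
\end{equation}

\paragraph{\bf Part A}
Let $Y$ be an eventually positive solution of $\kappa Y''+q_+Y=0$. By \eqref{K}, the function $R$ is bounded above. It is also bounded below, since once $R\le-K$ it would reach $-\infty$ in finite time. Thus $W=\kappa Y'/Y$ satisfies
$$W=O(t^{-1}),\qquad W'=-W^2/\kappa-q_+=O(t^{-2}).$$
Consequently $(W+W')^2-W^2=O(t^{-3})$. For large $T$ we get $W(T)^2\le\kappa$ and
$$W'+(W+W')^2/\kappa+q\le0\qquad\text{a.e. on }[T,\infty).$$
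Redefine $W(t)=W(T)$ for $t<T$, and choose $m\ge n_\Lambda(e^{T/\rho})$. Then $q_m=-1$ on $(-\infty,T]$, and $q_m\le q$. Hence
$$W'+(W+W')^2/\kappa+q_m\le0\qquad\text{a.e. on }\R .$$

Take any $g$ and put $p=y'/y$. With $W$, $W'$ and $q_m$ evaluated at $\tau(s)$, we have, for almost every $s$,
$$\kappa y'^2-\frac{\rm d}{{\rm d}s}\bigl(Wy^2\bigr)=\bigl(\kappa p^2-2p(W+W')-W'\bigr)y^2\ge q_my^2 .$$
Since $W$ is bounded and Lipschitz, integration gives $\int q_m(\tau)y^2\dd s\le\kappa\int y'^2\dd s$. This implies \eqref{form}, because $\cosh\pi\xi-1\ge\kappa\xi^2$. It remains to apply Theorem \ref{T1}.

\medskip
\paragraph{\bf Part B}
Fix $m$. We construct $g$ violating \eqref{form}. We will choose first a large $T_0\ge16K$, and then a large $T_1>T_0$. The constants $C$, and those in the $O$-terms, do not depend on $T_0$ and $T_1$. Put $\langle t\rangle=\max(t,T_0)$.

Let $Y$ solve $\kappa Y''+q_-Y=0$ with $Y(T_1)=1$ and $Y'(T_1)=K/T_1$. Since $Y$ has a zero to the right of $T_1$, there is a first point $T_2>T_1$ with $R(T_2)=-K$. On $[T_1,T_2]$ we have $Y>0$ and, by \eqref{K}, $|R|\le K$. Extend $Y$ from this interval to a positive continuous function on $\R$ by
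$$Y'/Y=K/\langle t\rangle\quad(t<T_1),\qquad Y'/Y=-K/t\quad(t>T_2).$$
Then $|Y'/Y|\le K/\langle t\rangle\le1/16$ everywhere. We integrate by parts on $[T_1,T_2]$, and integrate the powers of $t$ on the two adjacent intervals. By \eqref{K}, this gives
\begin{equation}\label{energy}
\begin{split}
\int_{T_0}^\infty(q_-Y^2-\kappa Y'^2)\dd t
&\ge\Bigl(\kappa K-\frac{\kappa K^2+M}{2K-1}\Bigr)\Bigl(\frac1{T_1}+\frac{Y(T_2)^2}{T_2}\Bigr)\\
&\ge\frac1{T_1}.
\end{split}
\end{equation}
Also,
\begin{equation}\label{tail}
\int_{-\infty}^{T_0}Y^2\dd t=\frac{T_0}{2K}\Bigl(\frac{T_0}{T_1}\Bigr)^{2K}.
\end{equation}

The function $s(t)=t-2\log Y(t)$ has derivative in $[7/8,9/8]$. Define $h\in L^2(\R)$ by $h(s(t))=Y(t)$, and put
$$g=\Lp\varphi,\qquad\varphi(x)=\frac{h(-\log x)}{\pi\sqrt x}.$$
Then $g\ge0$, $g\in L^2$, and $f(x)=\int_0^\infty\varphi(v)(x+v)^{-1}\dd v$. In other words,
$$y=k*h,\qquad k(s)=\frac1{2\pi\cosh(s/2)},\qquad\widehat k(\xi)=\frac1{\cosh\pi\xi}.$$
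We have $(\cosh\pi\xi-1)/\cosh^2\pi\xi\le\kappa\xi^2$. Hence the right-hand side of \eqref{form} is at most
\begin{equation}\label{rhs}
\kappa\int_\R h'^2\dd s=\kappa\int_\R\frac{Y'^2}{1-2Y'/Y}\dd t\le\int_\R\bigl(\kappa Y'^2+C\langle t\rangle^{-3}Y^2\bigr)\dd t .
\end{equation}

To estimate the left-hand side, let $s=s(t)$. Then $|h'(s)/h(s)|\le8K/(7\langle t\rangle)\le1/14$. Since $\langle t\rangle\le\langle t'\rangle(1+|t-t'|)$, it follows that
$$|h'(s+v)|\le C(1+|v|)e^{|v|/14}\,h(s)/\langle t\rangle,\qquad v\in\R .$$
The kernel $k$ is a probability density, and $k(v)\le e^{-|v|/2}$. Therefore
$$y(s)=Y(t)\bigl(1+O(\langle t\rangle^{-1})\bigr),\qquad y'(s)=O\bigl(Y(t)\langle t\rangle^{-1}\bigr).$$
For large $T_0$ this yields $\tau(s)=t+O(\langle t\rangle^{-1})$ and $\tau'(s)=1+O(\langle t\rangle^{-1})$. Taking $\tau$ as the new variable, we see that the left-hand side of \eqref{form} equals
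$$\int_\R q_m(\tau)Y(\tau)^2\bigl(1+O(\langle\tau\rangle^{-1})\bigr)\dd\tau
\ge\int_{T_0}^\infty(q-Ct^{-3})Y^2\dd t-C\int_{-\infty}^{T_0}Y^2\dd t .$$

Now fix $T_0$ so large that the terms $Ct^{-3}$ here and in \eqref{rhs} add up to at most $t^{-5/2}$ on $[T_0,\infty)$. By \eqref{energy} and \eqref{tail}, the left-hand side of \eqref{form} exceeds the right-hand side by at least
$$\frac1{T_1}-CT_0\Bigl(\frac{T_0}{T_1}\Bigr)^{2K}.$$
This is positive for large $T_1$. Thus $H_\rho(\Lambda_m)>1$ for every $m$, and Theorem \ref{T1} applies.

Theorem \ref{T4} is proved.\hfill$\Box$

\medskip
\paragraph{\bf Example 2.}
Let $\lambda_j^\rho=\pi j(1-c/\log^2j)$ for large $j$. Then $q(t)=c/t^2+O(t^{-3})$. If $c/\kappa>1/4$, comparison with Euler's equation shows that the equation in Part B is oscillatory. If $c/\kappa\le1/4$, then for large $t$
$$\frac{q_+(t)}\kappa\le\frac1{4t^2}+\frac1{4t^2\log^2t}.$$
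The equation with the coefficient on the right has the positive solution $\sqrt{t\log t}$, so the equation in Part A is not oscillatory. Hence, for every $\rho\ge1$, the sequence $\Lambda$ is a uniqueness set for $\F_\rho$ if and only if $c>\pi^2/8$.

\section{Application to translates of the Gaussian}

Here we prove Theorem \ref{T5}. We may assume that $Z$ is infinite. The Bargmann transform
$$\mathcal B\phi(z)=2^{1/4}\int_\R\phi(t)e^{2\pi tz-\pi t^2-\pi z^2/2}\dd t$$
maps $L^2(\R)$ unitarily onto the space of entire functions that are square integrable against $e^{-\pi|z|^2}\dd A$. The substitution $z=\sqrt{2/\pi}\,\zeta$ identifies this space with $\F_2$. A function $\phi$ annihilates our system if and only if $\mathcal B\phi$ vanishes on $Z$.

Put $Z'=\sqrt{\pi/2}\,Z$. We claim that the system is incomplete in $L^p(\R)$ if and only if $Z'$ is not a uniqueness set for $\F_2$. Note that Theorem \ref{T3}, with $\rho=2$, applies to $Z'$.

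Suppose that $\phi\in L^{p'}(\R)\setminus\{0\}$ annihilates the system, where $1/p+1/p'=1$. Then $\mathcal B\phi\ne0$, and H\"older's inequality gives $|\mathcal B\phi(z)|\le Ce^{\pi|z|^2/2}$. Dividing by two linear factors, we see that $Z'$ without two of its points is not a uniqueness set for $\F_2$. By Theorem \ref{T3}, neither is $Z'$.

Conversely, suppose that $Z'$ is not a uniqueness set. By Theorem \ref{T3} we may add one point and then divide by the corresponding linear factor. This gives $\phi\in L^2\setminus\{0\}$ which annihilates the system and satisfies $z\mathcal B\phi\in\mathcal B(L^2)$. The last condition means that the Hermite coefficients of $\phi$ satisfy $\sum n|\phi_n|^2<\infty$, that is, $t\phi,\phi'\in L^2$. Hence $\phi\in L^1\cap L^\infty\subset L^{p'}$, and the claim follows.

By Theorems \ref{T3} and \ref{T1}, the set $Z'$ is not a uniqueness set if and only if the moduli of the points on each half-axis have a tail with $H_2\le1$. After replacing $g$ by $\sqrt{\pi/2}\,g$, this is the inequality in Theorem \ref{T5}. The last assertion of the theorem is Example 2 with $\rho=2$.\hfill$\Box$

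\end{document}
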